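\documentclass[a4paper,10pt]{article}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[margin=2.6cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\e}{\varepsilon}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\N}{\mathbb N}
\newcommand{\T}{\mathbb T}
\newcommand{\ii}{{\rm i}}
\newcommand{\cO}{\mathcal O}
\newcommand{\cP}{\mathcal P}
\newcommand{\cS}{\mathcal S}
\newcommand{\cT}{\mathcal T}
\newcommand{\ad}{\operatorname{ad}}
\newcommand{\dist}{\operatorname{dist}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\begin{document}

\title{\bf Almost global stability of finite gap solutions of the Benjamin-Ono equation under quasi-linear perturbations}
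\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\noindent{\bf Abstract.}
We consider the Benjamin-Ono equation on the torus with a quasi-linear Hamiltonian perturbation of size $\e$ and arbitrary real analytic density $f(u,|\partial_x|^{1/2}u)$. We prove that almost every finite gap torus of dimension at least two, whatever its amplitude, is stable beyond all polynomial orders: for every $r$ and all large $s$, every solution starting $\e$-close to the torus in $H^s$ exists and stays $O(\e)$-close to it in $H^s$ for $|t|\le\e^{-r}$. The same holds for one gap tori if $f$ is a polynomial. There is no external parameter, and neither the density nor the initial datum has to be generic. The proof rests on a dichotomy: either the perturbed equation is a rescaled Benjamin-Ono equation, or the perturbation itself destroys all but finitely many resonances of each order.

\tableofcontents

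\section{Introduction}

This paper concerns the long time behaviour of large solutions of the perturbed Benjamin-Ono (BO) equation on $\T=\R/2\pi\Z$,
\begin{equation}\label{eq}
\partial_tu=\partial_x\big(|\partial_x|u-u^2+\e\nabla F(u)\big),\qquad
F(u)=\int f(u,\Lambda u),\qquad \Lambda:=|\partial_x|^{1/2}.
\end{equation}
Here $u$ is real valued, $f=f(u,p)$ belongs to $C^\infty(\R^2,\R)$, and an integral without differential denotes the mean over $\T$. The Hamiltonian of \eqref{eq} is
\[
H=H^{bo}+\e F,\qquad H^{bo}(u)=\int\Big(\frac12(\Lambda u)^2-\frac13u^3\Big).
\]
Since $\nabla F=f_u+\Lambda f_p$, the perturbation is in general of the same order as the dispersion. Kappeler and Montalto \cite[Section 1]{KM} proposed to show that, for a large set of finite gap solutions of the BO equation, all solutions of \eqref{eq} which start $\e$-close to one of them exist and remain $O(\e)$-close for a long time. We solve this problem, and we reach times longer than any power of $1/\e$.

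We first recall the Birkhoff coordinates. Let $H^s_0$ be the Sobolev space of real functions with zero mean. Let $\mathfrak h^\sigma$ be the space of complex sequences $(\zeta_n)_{n\ge1}$ with $\|\zeta\|_\sigma^2=\sum n^{2\sigma}|\zeta_n|^2<\infty$. By the work of G\'erard, Kappeler and Topalov (see \cite{GK,GKT} and \cite[Appendices A and B]{KM}), there is a map $\Phi:u\mapsto\zeta$ which, for every $s\ge0$, is a real analytic diffeomorphism $H_0^s\to\mathfrak h^{s+1/2}$. We denote its inverse by $\Psi$. The map is canonical, so that \eqref{eq} becomes $\dot\zeta_n=\ii\partial_{\bar\zeta_n}(H\circ\Psi)$. With $\gamma_n=|\zeta_n|^2$ one has
\begin{equation}\label{birk}
H^{bo}\circ\Psi=\sum_nn^2\gamma_n-\sum_{n,n'}\min(n,n')\gamma_n\gamma_{n'},\qquad \frac12\int u^2=\sum_nn\gamma_n .
\end{equation}
Translation by $x_0$ multiplies $\zeta_n$ by $e^{\ii nx_0}$, and the reflection $x\mapsto-x$ conjugates $\zeta_n$.

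Let $S$ be a finite, nonempty subset of $\N=\{1,2,\dots\}$. Put $N=\max S$ and $S^\bot=\N\setminus S$. The finite gap torus with actions $I\in\R_{>0}^S$ is
\[
\cT_I=\{u:\ \gamma_n(u)=I_n\ \ \forall n\in S,\quad \gamma_n(u)=0\ \ \forall n\in S^\bot\}.
\]
It is compact in every $H^s_0$ and invariant under the BO flow. We write $\dist_s$ for the distance in $H^s_0$.

\begin{theorem}\label{main}
Let $f:\R^2\to\R$ be real analytic. If $S$ has only one element, assume that $f$ is a polynomial. Then for Lebesgue almost every $I\in\R^S_{>0}$, the following holds for all $r>0$ and all $b\in(\frac12,1]$.
\begin{description}
\item[(St)] There is $s_*$ such that for every $s\ge s_*$ there are $C,\e_0>0$ with the following property. If $0<\e\le\e_0$ and $u_0\in H_0^s$ satisfies $\dist_s(u_0,\cT_I)\le\e^b$, then \eqref{eq} has a unique solution $u\in C([-\e^{-r},\e^{-r}],H^s_0)$ with $u(0)=u_0$, and
\[
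\dist_s(u(t),\cT_I)\le C\e^b\qquad\forall\,|t|\le\e^{-r}.
\]
\end{description}
\end{theorem}

The second theorem covers densities which are only smooth. We call $I$ {\em Diophantine} if for some $c,\tau>0$ one has $|j+\ell\cdot I|\ge c\langle\ell\rangle^{-\tau}$ for all nonzero $(j,\ell)\in\Z\times\Z^S$. Almost every $I$ has this property.

\begin{theorem}\label{smooth}
Let $f\in C^\infty(\R^2,\R)$ and let $S$ be any finite, nonempty subset of $\N$.

\noindent (i) If $I$ is Diophantine, then {\bf (St)} holds for all $b\in(\frac12,1]$ and $0<r<1+3b$. In particular, for $\e$-close data it holds for every $r<4$.

\noindent (ii) For almost every $\mu\in\R$, the conclusion of Theorem \ref{main} holds for the density $f+\mu u^4$.
\end{theorem}

\begin{remark}
(i) The initial data fill a whole neighbourhood of the torus, and the same norm appears in the assumption and in the conclusion. The case $b=1$ is the problem of \cite{KM}.

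\noindent (ii) For $|S|=1$, the assumption that $f$ is a polynomial is used only when $f_{up}=0$ and $f_{pp}$ is constant.

\noindent (iii) The index $s_*$ depends on $f,I,r,b$. In Theorem \ref{main} it comes from a compactness argument and is not explicit. We make no claim about infinite times or about densities depending on $x$.
\end{remark}

\noindent{\em Related work.}
The closest result is due to Kappeler and Montalto \cite{KM2}. For semilinear perturbations of the KdV equation they prove the analogue of {\bf (St)} with $b=1$ for times of order $\e^{-2}$. They name resonances of order four as an obstruction to longer times, and they expect an improvement when the momentum is conserved. Huang \cite{H1} treats all KdV finite gap tori, including resonant ones, for times of order $\e^{-1}$, and for longer times if a priori bounds are assumed. Berti, Kappeler and Montalto \cite{BKM} show that many of these tori persist under quasi-linear perturbations.

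For the BO equation, Bambusi and G\'erard \cite{BGe} prove stability in the energy norm for exponentially long times, near all tori with $S=\{1,\dots,N\}$. They need a perturbing vector field which is bounded on $H^{1/2}_0$, and this excludes \eqref{eq} even for $f=u^4$. For $f=f(u)$ and small amplitudes, Bernier and Gr\'ebert \cite{BeG} obtain arbitrary polynomial times for typical data, and Huang \cite{H2} constructs infinite dimensional invariant tori.

Almost global stability in high Sobolev norms for all nearby data is known near equilibria, when an external parameter makes the frequencies nonresonant (see e.g.\ \cite{BGr}, and \cite{BD} for a quasi-linear equation). It is also known near plane waves of the Schr\"odinger equation \cite{FGL}. We know of no earlier result of this kind near large multi-gap tori, even for semilinear perturbations.

\smallskip
\noindent{\em Outline of the proof.}
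On $\cT_I$ the BO frequencies are
\begin{equation}\label{omega}
\omega_n=n^2-2\sum_{m\in S}\min(m,n)I_m .
\end{equation}
For $n\ge N$ they differ from $n^2$ by a constant. So there are infinitely many exact resonances which no choice of $I$ removes. The proof has three parts.

First, averaging $F$ changes $\omega_n$ into $\omega_n+\e\nu_n(I)$. The use of such corrections to lift a degeneracy goes back to Arnold \cite{Ar}. We compute $\nu_n$ at one gap potentials and find that, as a function of $n$, it has a pole which moves with the action, unless \eqref{eq} is a rescaled BO equation. This yields nonresonance conditions of every order, with a loss of a power of the {\em largest} index.

Second, we construct formal integrals. Their coefficients lose many derivatives, but they still control the Birkhoff coordinates with $n\le\e^{-\beta}$. The exponent $\beta>0$ does not depend on $s$. No canonical transformation of the phase space is carried out.

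Third, we treat the remaining frequencies in the original variable $u$, by testing the equation against WKB solutions. As long as $u$ is bounded in $H^s$, the $H^s$ norm of its part at frequency $\lambda$ exceeds a multiple of its initial size by at most $O((1+t)\lambda^{-M})$, and $M\to\infty$ as $s\to\infty$. The two estimates match when $M\beta$ is large compared with $r$. The pseudo-differential coordinates of \cite{KM} are not needed.

\smallskip
\noindent{\em Comments.}
A normal form for low modes is combined with a separate estimate for high modes in \cite{BFG,BBGI}, for small solutions of semilinear equations. Our high frequency estimate is a nonlinear relative of Bourgain's bound \cite{Bo} for linear Schr\"odinger equations. The first two terms of our WKB phase correspond to the changes of variables of Alazard and Baldi \cite{AB}. The passage from linear independence to measure estimates follows the pattern of degenerate KAM theory \cite{Ru,BBM}.

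\smallskip
\noindent{\em Notations.}
We write $D=-\ii\partial_x$, $\langle g|g'\rangle=\int g\overline{g'}$, $\|g\|=\|g\|_0$ and $\langle\ell\rangle=\max(1,|\ell|)$. The projection onto the Fourier modes in a set $E$ is $\Pi_E$. For a finitely supported integer sequence $k=(k_n)_{n\ge1}$ we put $|k|=\sum|k_n|$ and $k\cdot w=\sum k_nw_n$. Its restriction to $S^\bot$ is $k_\bot$, and $n(k)$ is the largest index in its support, with $n(0)=0$.

\smallskip
\noindent{\em Organization.}
Sections \ref{sec2}, \ref{sec3} and \ref{sec4} contain the three parts above, and Section \ref{sec5} puts them together. Appendix \ref{appA} computes derivatives of $\Psi$ at finite gap potentials. Appendix \ref{appB} proves local existence and uniqueness for \eqref{eq}.

\section{The frequency corrections $\nu_n$}\label{sec2}

We call $k$ {\em resonant} if
\begin{equation}\label{res}
\sum_nnk_n=0,\qquad\sum_nn^2k_n=0,\qquad\sum_n\min(m,n)k_n=0\quad\forall m\in S .
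\end{equation}
Thus $k$ annihilates $n^2$, and also every continuous piecewise affine function of $n$ which vanishes at $0$ and has its corners in $S$. For an integer $L\ge N$ define
\[
w^L_n=(n-m)(m'-n)\quad\text{if }m\le n\le m'\text{ and }m<m'\text{ are consecutive in }S\cup\{0,L+1\}.
\]
This weight vanishes on $S$ and is positive on $S^\bot\cap[1,L]$.

\begin{lemma}\label{reslem}
Let $k$ be resonant. Then:

\noindent (i) $|k|\lesssim|k_\bot|$, and $k\cdot w^L=0$ if $n(k)\le L$;

\noindent (ii) if $k\ne0$, then $|k_\bot|\ge3$;

\noindent (iii) if $|k_\bot|\le4$, then $n(k)$ is bounded in terms of $N$.
\end{lemma}

\begin{proof}
(i) The matrix $(\min(m,m'))_{m,m'\in S}$ is positive definite, and $\min(m,n)\le N$. This gives the first claim. The second holds because $w_n^L+n^2$ is piecewise affine of the above kind on $[0,L+1]$.

(ii) Suppose that $k\neq0$ and $|k_\bot|\le2$. By (i), and up to the sign of $k$, the sequence $k_\bot$ has entries $1$ and $-1$ at two indices $a>a'$. Testing with $(n-N)_+$ gives $a<N$. Let $m<a<m'$ with $m,m'$ consecutive in $S\cup\{0\}$. The function $\min(m',n)-\min(m,n)$ takes only the values $0$ and $m'-m$ on $S$. Testing with it shows that $m'-m$ divides $(a-m)-(a'-m)_+$. But this number lies strictly between $0$ and $m'-m$.

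(iii) List the indices $n>N$ of $k$, with multiplicity and sign, as $N+a_1,\dots,N+a_e$, where $e\le4$. No value occurs with both signs. Testing with $(n-N)_+$ and with $(n-N)_+^2-w_n^N1_{n\le N}$ gives
\[
\sum\pm a_i=0,\qquad\Big|\sum\pm a_i^2\Big|\le(4-e)N^2 .
\]
The cases $e=1,2$ are impossible. If $e=3$, then after relabelling $a_1=a_2+a_3$ and $2a_2a_3\le N^2$. If $e=4$, both sums vanish. This rules out $a_1=a_2+a_3+a_4$, and in the case $a_1+a_2=a_3+a_4$ it forces $\{a_1,a_2\}=\{a_3,a_4\}$, which is excluded.
\end{proof}

Let $P=F\circ\Psi$. For $n\in S$, let $\nu_n(I)$ be the derivative with respect to $I_n$ of the mean of $P$ over $\Phi(\cT_I)$. For $n\in S^\bot$, let $\nu_n(I)$ be the mean of $\partial_{\zeta_n}\partial_{\bar\zeta_n}P$ over $\Phi(\cT_I)$. The sequence $\nu(I)$ is real and depends linearly on $f$. We shall use the following condition on $I$.
\begin{description}
\item[(NR)] For every $d$ there is $L$ such that $|k\cdot\nu(I)|\ge n(k)^{-L}$ whenever $|k|\le d$ and $n(k)>L$.
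\end{description}
Let $\mathcal F_{\rm int}$ be the linear span of the densities $1,u,p,u^2,u^3,p^2$. The main result of this section is the following dichotomy.

\begin{theorem}\label{dich}
Under the assumptions of Theorem \ref{main}, either $f\in\mathcal F_{\rm int}$, or {\bf (NR)} holds for almost every $I$.
\end{theorem}

For the rest of the section $f$ is real analytic. Then all the $\nu_n$ are real analytic on $\R^S_{>0}$. For $n\in S^\bot$ we also view $\nu_n$ as a real analytic function of $\zeta\in\C^S$, invariant under rotation of each coordinate.

\begin{lemma}\label{expan}
There are real analytic, rotation invariant functions $c_j$ on $\C^S$ such that for every $J$,
\[
\nu_n=\sum_{j=-4}^Jc_jn^{-j/2}+O(n^{-(J+1)/2})\qquad\text{as }n\to\infty,
\]
in every $C^l$ norm on compact sets.
\end{lemma}

\begin{proof}
Let $q$, $V_n$, $U_n$ be the values of $\Psi$, $\partial_{\zeta_n}\Psi$, $\partial_{\zeta_n}\partial_{\bar\zeta_n}\Psi$ at $\zeta\in\C^S$. Let $a_0,a_1,a_2$ be $f_{uu},f_{up},f_{pp}$ evaluated at $(q,\Lambda q)$. By the chain rule,
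\begin{equation}\label{chain}
\partial_{\zeta_n}\partial_{\bar\zeta_n}P=dF(q)[U_n]+\int\Big(a_0|V_n|^2+2a_1\Re(V_n\overline{\Lambda V_n})+a_2|\Lambda V_n|^2\Big).
\end{equation}
By Lemma \ref{deriv}(i), $U_n$ and $v=n^{-1/2}e^{-\ii nx}V_n$ are real analytic in $(x,\zeta,1/n)$ near $1/n=0$. Moreover $\Lambda V_n=n^{1/2}e^{\ii nx}|n+D|^{1/2}v$. For $J\ge1$ one has, uniformly in $j\in\Z$,
\[
|n+j|^{1/2}=\sum_{i<J}\binom{1/2}{i}n^{1/2-i}j^i+O(n^{1/2-J}|j|^J).
\]
Insert these expansions into \eqref{chain} and average over the rotations.
\end{proof}

\begin{proposition}\label{rank}
Under the assumptions of Theorem \ref{main}, if the functions $c_j$ span a space of finite dimension, then $f\in\mathcal F_{\rm int}$.
\end{proposition}

\begin{proof}
{\em Formula at one gap potentials.} Fix $m\in S$. For $-1<\varrho<1$ put
\[
q_\varrho(x)=2\sum_{j\ge1}\varrho^j\cos jx,\qquad g=\frac{\varrho^2}{1-\varrho^2},\qquad\xi=\frac nm,\qquad t=\xi+g,
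\]
\begin{equation}\label{E}
E_t(x)=(1-\varrho e^{-\ii x})\Big(\frac t{1-\varrho e^{\ii x}}+\frac{\varrho e^{\ii x}}{(1-\varrho e^{\ii x})^2}\Big)=\sum_{j\ge-1}e_je^{\ii jx}.
\end{equation}
Here $e_{-1}=-\varrho t$, and $e_j=(1-\varrho^2)(\xi+j)\varrho^j$ for $j\ge0$. Consider the point where $\zeta_m=-\sqrt m\,\varrho(1-\varrho^2)^{-1/2}$ and all other coordinates vanish. By Lemma \ref{deriv}(ii), for $n\geq N+2$,
\begin{equation}\label{V}
q(x)=mq_\varrho(mx),\qquad V_n(x)=-\Big(\frac{m(\xi-1)}{t(t-1)}\Big)^{1/2}e^{\ii nx}E_t(mx),
\end{equation}
and for $\varrho\ne0$ one has $U_n=\alpha_n\partial_gq$ with a real number $\alpha_n$. By translation invariance, \eqref{chain} equals $\nu_n$ at this point, without averaging.

To find $\alpha_n$, apply \eqref{chain} to the density $u^2/2$. By \eqref{birk} we have $\frac12\int q^2=m^2g$, and hence $n=m^2\alpha_n+\|V_n\|^2$. The function $F(q)$ is even in $\varrho$, so it is an analytic function $\mathsf F(g)$ of $g$. From now on evaluate $a_0,a_1,a_2$ at $(mq_\varrho,m^{3/2}\Lambda q_\varrho)$. They are even in $x$, so their Fourier coefficients are real. We obtain
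\begin{equation}\label{nu}
\begin{aligned}
\nu_n=\frac{\xi\,\mathsf F'}m+\frac{m(\xi-1)}{t(t-1)}\Big[\,&m\sum_{j,j'\ge-1}\widehat{a_2}(j-j')\,e_je_{j'}\sqrt{\xi+j}\sqrt{\xi+j'}\\
&+2\sqrt m\sum_{j\ge-1}e_j\,\widehat{a_1E_t}(j)\sqrt{\xi+j}+\int\Big(a_0-\frac{\mathsf F'}{m^2}\Big)|E_t|^2\Big].
\end{aligned}
\end{equation}
Write this as $\sum_{\mathfrak r}R_{\mathfrak r}(\xi,\varrho)\,\mathfrak r(\xi)$. Here $\mathfrak r$ runs over the radicals $1$, $\sqrt{\xi+j}$ and $\sqrt{\xi+j}\sqrt{\xi+j'}$ with $-1\le j<j'$. Each $t(t-1)R_{\mathfrak r}$ is a polynomial in $\xi$ with coefficients analytic in $\varrho$.

\smallskip
{\em Absence of moving poles.} Use a superscript $(l)$ for the coefficient of $\varrho^l$ in the Taylor series at $\varrho=0$. The $R^{(l)}_{\mathfrak r}$ are rational functions of $\xi$. Since $e_j=O(\varrho^{|j|})$, only finitely many of them are nonzero for a given $l$. Hence $\nu^{(l)}(\xi)=\sum R_{\mathfrak r}^{(l)}\mathfrak r$ is a convergent Laurent series in $\xi^{-1/2}$ for large $\xi$. By Lemma \ref{expan}, its coefficients are $m^{-j/2}c_j^{(l)}$. The matrix $(c_j^{(l)})_{j,l}$ has finite rank by assumption. So the functions $\nu^{(l)}$ span a space of finite dimension.

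The radicals are linearly independent over $\C(\xi)$, because they have distinct monodromies around the points $-j$. Therefore, for each $\mathfrak r$, the $R_{\mathfrak r}^{(l)}$ span a finite dimensional space $X_{\mathfrak r}$ of rational functions. If a finite linear combination of evaluations at points $\xi>1$ annihilates $X_{\mathfrak r}$, then by analyticity in $\varrho$ it annihilates $R_{\mathfrak r}(\cdot,\varrho)$. Thus $R_{\mathfrak r}(\cdot,\varrho)\in X_{\mathfrak r}$ for all $\varrho$, and its poles lie in a fixed finite set. The point $t=1$, that is $\xi=1-g$, moves with $\varrho$. So the residue of $R_{\mathfrak r}$ at this point vanishes for all but finitely many $\varrho$, and by continuity for all $\varrho\in(0,1)$.

\smallskip
{\em The dependence of $f$ on $p$.} Let $\varrho>0$ be so small that $g<1$. At $t=1$, the numbers $\xi-1$ and $e_j$, $j\ge-1$, are all nonzero. The vanishing of the residues for $\mathfrak r\ne1$ therefore means that
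\[
a_2\text{ is independent of }x,\qquad\widehat{a_1E_1}(j)=0\quad\forall j\ge-1 .
\]
With $z=e^{\ii x}$ one has $E_1=(1-\varrho\bar z)(1-\varrho z)^{-2}$. Since $a_1$ is real, the second condition says that $a_1\overline{E_1}=z^2G$ with $G$ in the Hardy space of the disc. Hence
\[
a_1=\frac{(z-\varrho)^2G}{1-\varrho z}.
\]
A real function in the Hardy space is constant, and this one vanishes at $z=\varrho$. So $a_1=0$.

The Jacobian of $(\varrho,x)\mapsto(q_\varrho,\Lambda q_\varrho)$ at $x=\pi/2$ has modulus $8(\sqrt2-1)\varrho^2+O(\varrho^3)$. Thus $f_{up}$ vanishes on an open set, and hence everywhere. Then $f_{pp}$ depends only on $p$. It is constant on an interval, since $a_2$ is independent of $x$. We conclude that $f=\alpha p^2+\alpha'p+f_1(u)$ with constants $\alpha,\alpha'$.

\smallskip
{\em The dependence of $f$ on $u$.} The density $p$ has zero integral. For the density $\frac12p^2-\frac13u^3$ one has $\nu_n=\omega_n$, and only two of the $c_j$ are nonzero. After subtracting multiples of these densities, we may assume that $f=f(u)$. Since $|E_1|^2=(1+g)(1+q_\varrho)$, the vanishing of the residue for $\mathfrak r=1$ reads
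\begin{equation}\label{B}
\mathcal B\phi:=\int\phi''(q_\varrho)(1+q_\varrho)-\frac d{dg}\int\phi(q_\varrho)=0\quad\text{for all }g>0,\qquad\phi(u):=f(mu).
\end{equation}
By Laplace's integral formula, $\int(1+q_\varrho)^d$ is the Legendre polynomial of degree $d-1$ evaluated at $1+2g$. Its leading term is $\binom{2d-2}{d-1}g^{d-1}$. In particular $\int q_\varrho^2=2g$ and $\int q_\varrho^3=6g^2$, so that $\mathcal B$ annihilates polynomials of degree at most three. For $d\ge4$, $\mathcal B(1+u)^d$ is a polynomial in $g$ with leading term
\[
(d-2)(d-3)\binom{2d-4}{d-2}g^{d-2}.
\]
If $f$ is a polynomial, \eqref{B} therefore forces $\deg f\le3$.

Finally let $|S|\ge2$. Remove from $f=\sum f_du^d$ its terms of degree at most three, and suppose that $f\ne0$. Let $l\ge2$ be minimal with $(f_{2l-1},f_{2l})\ne0$. From $q_\varrho=2\varrho\cos x+2\varrho^2\cos2x+O(\varrho^3)$ and evenness in $\varrho$ we get, for $i\ge1$,
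\[
\int q_\varrho^{2i}=\binom{2i}ig^i+O(g^{i+1}),\qquad\int q_\varrho^{2i-1}=(i-1)\binom{2i}ig^i+O(g^{i+1}).
\]
It follows that
\[
\mathcal B\phi=l(l-1)\binom{2l}lm^{2l-1}\big((l-2)f_{2l-1}+mf_{2l}\big)g^{l-1}+O(g^l).
\]
As \eqref{B} holds for two different values of $m$, we get $f_{2l}=0$ and $(l-2)f_{2l-1}=0$. Since $f_3=0$, this contradicts the choice of $l$.
\end{proof}

To make Proposition \ref{rank} quantitative we need a bound on generalized Vandermonde determinants.

\begin{lemma}\label{vdm}
Let $G_1,\dots,G_e$ be real and smooth near $0$, with orders of vanishing $0\le j_1<\dots<j_e<\infty$ at $0$. There is $C$ such that for all sufficiently small $x_1>\dots>x_e>0$,
\[
|\det(G_l(x_i))|\ge C^{-1}x_e^C\prod_{i<i'}(x_i-x_{i'}).
\]
\end{lemma}

\begin{proof}
Divide the $i$th column by $G_1(x_i)$ and subtract consecutive columns. Up to a sign depending only on $e$, this gives
\[
\det(G_l(x_i))=\pm\prod_iG_1(x_i)\int_{x_2}^{x_1}\!\!\cdots\int_{x_e}^{x_{e-1}}\det\big((G_{l+1}/G_1)'(t_i)\big)_{1\le l,i<e}\,dt_{e-1}\cdots dt_1 .
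\]
The functions $(G_{l+1}/G_1)'$ again satisfy the hypothesis. Compare with the same identity for the monomials $x^{j_l}$. By induction, the ratio $\det(G_l(x_i))/\det(x_i^{j_l})$ has a fixed sign and stays away from zero. Finally, $\det(x_i^{j_l})$ is the Vandermonde determinant times a Schur polynomial, and the latter has nonnegative integer coefficients.
\end{proof}

\begin{proof}[Proof of Theorem \ref{dich}]
Let $f\notin\mathcal F_{\rm int}$. Fix $d$ and a closed cube $\mathcal K\subset\R_{>0}^S$. By Proposition \ref{rank} and analyticity, the $c_j$ span an infinite dimensional subspace of $C(\mathcal K)$. We claim that there is an integer $\tau\ge1$ such that
\begin{equation}\label{trans}
\max_{|\alpha|\le\tau}|\partial_I^\alpha(k\cdot\nu)(I)|\ge n(k)^{-\tau}\qquad\forall I\in\mathcal K,\quad|k|\le d,\quad n(k)>\tau .
\end{equation}

Suppose not, and choose a counterexample $(k,I)$ for each $\tau$. Along a subsequence $\tau\to\infty$,
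\[
k\cdot\nu=\nu^\flat+\sum_{i=1}^e\kappa_i\nu_{n_i},\qquad n_1<\dots<n_e,\qquad n_1\to\infty,
\]
where $e\ge1$, the nonzero integers $\kappa_i$ and the analytic function $\nu^\flat$ do not depend on $\tau$. Put $x_i=n_i^{-1/2}$. Let $X_J$ be the span of $\nu^\flat$ and the $c_j$ with $j\le J$. By Lemma \ref{expan}, $k\cdot\nu$ differs from an element of $X_J$ by $O(x_1^{J+1})$ in every $C^l(\mathcal K)$. The space $X_J$ has finite dimension and consists of analytic functions. By compactness there is $l$ with
\[
\|G\|_{C(\mathcal K)}\lesssim\max_{|\alpha|\le l}|\partial^\alpha G(I')|\qquad\forall G\in X_J,\quad I'\in\mathcal K .
\]
Since \eqref{trans} fails and $n(k)^{-\tau}\le x_1^{2\tau}$, we deduce that $\|k\cdot\nu\|_{C(\mathcal K)}=O(x_1^{J})$ for every $J$.

Choose $0<j_1<\dots<j_e$ with $c_{j_l}\notin X_{j_l-1}$. Choose bounded real functionals $\Gamma_l$ on $C(\mathcal K)$ which vanish on $X_{j_l-1}$ and satisfy $\Gamma_l(c_{j_l})=1$. By Borel's lemma there are smooth functions $G_l$ with Taylor series $\sum_j\Gamma_l(c_j)x^j$. The order of $G_l$ at $0$ is $j_l$. Applying $\Gamma_l$ to $k\cdot\nu$ gives
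\begin{equation}\label{sys}
\sum_i\kappa_iG_l(x_i)=O(x_1^J)\qquad\text{for every }J\text{ and }1\le l\le e .
\end{equation}
Along a further subsequence, each ratio $\log x_i/\log x_1$ converges in $[1,\infty]$. Let the limit be finite exactly for $i\le e'$, where $e'\ge1$. The terms with $i>e'$ can be absorbed in the right hand side of \eqref{sys}. For $i<i'\le e'$ we have $x_{i'}\ge x_1^C$. Also $x_i-x_{i'}\gtrsim x_1^{3C}$, because the $n_i$ are distinct integers. By Lemma \ref{vdm}, the inverse of the matrix $(G_l(x_i))_{l,i\le e'}$ is bounded by a fixed power of $1/x_1$. Then \eqref{sys} gives $\kappa_1=0$. This contradiction proves \eqref{trans}.

Now let $|k|\le d$ and let $n=n(k)$ be large. By Lemma \ref{expan}, $\|k\cdot\nu\|_{C^{\tau+1}(\mathcal K)}\lesssim n^2$. So $\mathcal K$ splits into $O(n^{(\tau+2)|S|})$ cubes, on each of which one fixed directional derivative of $k\cdot\nu$ of order at most $\tau$ has modulus $\gtrsim n^{-\tau}$. For a function on an interval and $l\geq1$, the set $\{|G|\le\delta\}$ has measure at most $C_l(\delta/\inf|G^{(l)}|)^{1/l}$. For $L>\tau$ this yields
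\[
\big|\{I\in\mathcal K:\ |k\cdot\nu(I)|<n^{-L}\}\big|\lesssim n^{(\tau+2)|S|+1-L/\tau}.
\]
There are at most $(2n+1)^d$ such $k$ for each $n$. For large $L$ the measures are summable. By the Borel-Cantelli lemma, almost every $I\in\mathcal K$ lies in only finitely many of these sets, and we exclude the corresponding $k$ by increasing $L$. A countable union over $d$ and $\mathcal K$ completes the proof.
\end{proof}

\section{The perturbed BO Hamiltonian in normal form}\label{sec3}

Fix a smooth density $f$, a Diophantine vector $I$, and $b\in(\frac12,1]$. Near $\cT_I$ we use the coordinates $(\theta,y,z)$ given by
\[
\zeta_n=\sqrt{I_n+y_n}\,e^{\ii\theta_n}\quad(n\in S),\qquad\zeta_n=z_n\quad(n\in S^\bot).
\]
Since $\cT_I$ is compact, $\dist_s(u,\cT_I)$ is comparable to $|y|+\|z\|_{s+1/2}$ in a neighbourhood of it. Put $Y_n=y_n$ for $n\in S$ and $Y_n=|z_n|^2$ for $n\in S^\bot$. Up to a constant,
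\[
H=H_0+\e P,\qquad H_0=\omega\cdot Y-\sum_{n,n'}\min(n,n')Y_nY_{n'} .
\]
The vector field of $G$ is $X_G=(\partial_yG,-\partial_\theta G,\ii\partial_{\bar z}G)$. We set $\ad_GG'=\{G,G'\}=dG'[X_G]$.

\smallskip
\noindent{\bf Formal Hamiltonians.}
A monomial $\mathfrak m=e^{\ii\ell\cdot\theta}y^\alpha z^a\bar z^{a'}$ has {\em degree} $|\alpha|+|a|+|a'|$ and {\em harmonic} $k=(\ell,a-a')$. Let $n(\mathfrak m)$ be the largest index of a factor $z_n$ or $\bar z_n$, or $1$ if there is none. If $G$ is a function of $Y$, then
\begin{equation}\label{adact}
\{G,\mathfrak m\}=\ii(k\cdot\partial_YG)\,\mathfrak m .
\end{equation}
We only admit monomials with zero momentum, $\sum nk_n=0$. For $\tau\ge0$, let $\cP_d^\tau$ be the Fr\'echet space of sums $\sum c_{\mathfrak m}\mathfrak m$ over such monomials of degree $d$, with
\[
|c_{\mathfrak m}|\le C_A\langle\ell\rangle^{-A}n(\mathfrak m)^\tau\qquad\text{for every }A .
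\]
Put $\cP_d=\bigcup_\tau\cP_d^\tau$.

\begin{lemma}\label{alg}
(i) The bracket is continuous from $\cP_d^\tau\times\cP_{d'}^{\tau'}$ to $\cP_{d+d'-1}^{\tau+\tau'}\oplus\cP_{d+d'-2}^{\tau+\tau'}$. The second component vanishes if $d=0$.

\noindent (ii) For $\sigma\ge1$, an element of $\cP_d^{2\sigma}$ defines a continuous homogeneous polynomial of degree $d$ in $(y,z)\in\R^S\times\mathfrak h^\sigma$, which is smooth in $\theta$. The bounds are uniform on bounded subsets of $\cP_d^{2\sigma}$.

\noindent (iii) For $d\le1$, the space $\cP_d^\tau$ does not depend on $\tau$.
\end{lemma}

\begin{proof}
(i) The $(\theta,y)$ part of the bracket lowers the degree by one, and the $z$ part lowers it by two. A given monomial $\mathfrak m$ of the bracket arises from a splitting $\ell=\ell'+\ell''$ and one of boundedly many splittings of its other factors. In the $z$ part, the contracted index is then determined by the momentum condition, and it is $O(\langle\ell'\rangle n(\mathfrak m))$. The sum over $\ell'$ converges and decays rapidly in $\ell$.

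(ii), (iii) Let $n_1\ge n_2\ge\dots$ be the indices of the factors $z,\bar z$. The momentum condition gives $n_1\lesssim\langle\ell\rangle$ if there is only one such factor, which proves (iii). Otherwise it gives $n_1^{2\sigma}\lesssim\langle\ell\rangle^\sigma n_1^\sigma n_2^\sigma$. For fixed $\ell$, the sum over the indices is a convolution. Apply Young's inequality with two factors in $\ell^2$ and the others in $\ell^1\supset\mathfrak h^\sigma$.
\end{proof}

We give $\e^jG$, with $j\in\Z$ and $G\in\cP_d$, the {\em weight} $j+bd$. Negative powers of $\e$ are allowed. Let $\mathcal A$ be the Lie algebra of formal sums $\sum\e^jG_{j,d}$, $G_{j,d}\in\cP_d$, with only finitely many nonzero terms below any given weight. Let $\cO(W)$ denote the sums whose terms all have weight at least $W$. Then
\[
\{\cO(W),\cO(W')\}\subset\cO(W+W'-2b).
\]
An element is called resonant if all its harmonics are resonant.

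The function $P$ is smooth on $\mathfrak h^{5/2}$ and translation invariant. So its Taylor term of degree $d$ in $(y,z)$ belongs to $\cP_d^{5d/2}$, and the Taylor series of $H$ lies in $\mathcal A$.

We use two kinds of generators $\chi\in\mathcal A$. If $\chi\in\cO(3b)$, then $\ad_\chi$ raises the weight by at least $b$. If $\chi$ contains only positive powers of $\e$, then $\ad_\chi$ raises the power of $\e$, and by Lemma \ref{alg}(i) it lowers the degree by at most one. Since $b\le1$, it does not lower the weight. In both cases $e^{\ad_\chi}$ is a well defined automorphism of $\mathcal A$ which preserves each $\cO(W)$.

\begin{proposition}\label{nf}
Let $W>0$. Assume that {\bf (NR)} holds or that $W\le1+5b$. Then there are $L\ge N$, an element $\chi\in\mathcal A$ with only positive powers of $\e$, and finitely many resonant elements $\chi_0,\dots,\chi_{i_*}\in\cO(3b)$ with the following property. For
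\[
\mathcal U=e^{\ad_{\chi_{i_*}}}\cdots e^{\ad_{\chi_0}}e^{\ad_\chi},
\]
all terms of $\mathcal UH$ of weight less than $W$ have resonant harmonics $k$ with $n(k)\le L$.
\end{proposition}

\begin{proof}
{\em Nonresonant harmonics.} Let $k$ have zero momentum and be nonresonant. By \eqref{omega} and \eqref{res}, $k\cdot\omega=j+\ell'\cdot I$ with integers $(j,\ell')\ne0$ and $|\ell'|\lesssim|k|$. Hence $|k\cdot\omega|\gtrsim|k|^{-\tau}$, and $\ad_{\omega\cdot Y}$ is invertible on the nonresonant part of each $\cP_d$. By \eqref{adact}, $\ad_{H_0}-\ad_{\omega\cdot Y}$ preserves harmonics and raises the degree. A Neumann series then inverts $\ad_{H_0}$ on the nonresonant part of $\prod_d\cP_d$.

Let $\chi=\sum_{j\ge1}\e^j\chi^{(j)}$ with $\chi^{(j)}\in\prod_d\cP_d$. The coefficient of $\e^j$ in $e^{\ad_\chi}H$ is $-\ad_{H_0}\chi^{(j)}$ plus terms involving only the earlier $\chi^{(i)}$. We can thus choose the $\chi^{(j)}$ successively so that
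\[
e^{\ad_\chi}H=H_0+\e Z,\qquad Z=\sum_{j\ge0}\e^jZ_j\ \text{ resonant},
\]
and $Z_0$ is the resonant part of $P$. The terms of $\e Z$ of weight less than $1+5b$ have degree at most four. If $W\le1+5b$, we conclude by Lemma \ref{reslem}(iii).

\smallskip
{\em Resonant harmonics.} Assume {\bf (NR)} and put $\eta=2b-1\in(0,b]$. Let $H_1$ be the part of $H_0+\e Z$ with harmonic zero. It is a series in $\e$ and $Y$. For resonant $k$,
\[
k\cdot\partial_YH_1=-2\sum_{n'\in S^\bot}|z_{n'}|^2\sum_n\min(n,n')k_n+\e\,k\cdot\nu+\e\,(\text{terms of weight at least }b).
\]
The first sum contains no $y$, by \eqref{res}, and so it has weight $2b=1+\eta$. Therefore, for resonant $G\in\cO(W')$,
\begin{equation}\label{hom}
\{H_1,G\}\in\e\{\nu\cdot Y,G\}+\e\,\cO(W'+\eta).
\end{equation}

Put $W_i=3b+i\eta$. We show by induction that after $i$ further steps the Hamiltonian is $H_1+\e(G_i+R_i)$, with $G_i\in\cO(3b)$ and $R_i\in\cO(W_i)$ resonant, and with $n(k)$ bounded on the harmonics of $G_i$. For $i=0$ this holds with $G_0=0$, by Lemma \ref{reslem}(ii).

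The terms of $R_i$ of weight less than $W_{i+1}$ have bounded degree. By Lemma \ref{reslem}(i), their harmonics satisfy $|k|\le d$ for some $d$. Take $L_i$ from {\bf (NR)} for this $d$. Split these terms as $R'+R''$, according to whether $n(k)\le L_i$ or $n(k)>L_i$. Solve $\{\nu\cdot Y,\chi_i\}=R''$ by dividing by $\ii k\cdot\nu$. This costs a fixed power of $n(\mathfrak m)$, so $\chi_i\in\cO(W_i)$. By \eqref{hom}, and since $\ad_{\chi_i}$ raises weights by at least $W_i-2b\geq b$,
\[
e^{\ad_{\chi_i}}\big(H_1+\e(G_i+R_i)\big)\in H_1+\e(G_i+R')+\e\,\cO(W_{i+1}).
\]
All new terms are resonant, because harmonics add under brackets. We stop when $W_{i+1}\ge W$ and let $L$ be the largest of $N$ and the $L_i$.
\end{proof}

\noindent{\bf Almost conserved quantities.}
We now return to true solutions. It is essential that $\beta$ below does not depend on $s$.

\begin{proposition}\label{low}
Let $r>0$. Assume that {\bf (NR)} holds or that $r<1+3b$. There are $\beta>0$ and $s_1$ such that for each $s\ge s_1$ there is $C$ with the following property. Let $B\ge1$, let $\e$ be small enough in terms of $s$ and $B$, and put $\delta=\e^b$, $K=\e^{-\beta}$. Let $u\in C([0,T],H_0^s)$, with $T\le\e^{-r}$, be a solution of \eqref{eq} such that
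\[
\dist_s(u(0),\cT_I)\le\delta,\qquad\dist_s(u(t),\cT_I)\le B\delta\quad\forall t\in[0,T].
\]
Then $|y(t)|+\|(z_n(t))_{n\le K}\|_{s+1/2}\le C\sqrt B\,\delta$ on $[0,T]$.
\end{proposition}

\begin{proof}
Choose $W>r+2b$ such that Proposition \ref{nf} applies, and put $\sigma=s+\frac12$. We use the sequences
\[
w^{(m)}_n=\min(m,n)\quad(m\in S),\qquad w^*_n=\begin{cases}w_n^L&n\le L,\\ n^{2\sigma}&L<n\le K,\\0&n>K.\end{cases}
\]
If $w$ is any of them, then $k\cdot w=0$ for all resonant $k$ with $n(k)\le L$. Hence $\{\mathcal UH,w\cdot Y\}\in\cO(W)$, and so $\{H,\mathcal U^{-1}(w\cdot Y)\}\in\cO(W)$.

Let $J_w$ be the sum of the terms of $\mathcal U^{-1}(w\cdot Y)$ of weight less than $W+2$. Let $P_*$ be the Taylor polynomial of $P$ of a fixed degree $d_*\ge2W+4$, and put $H_*=H_0+\e P_*$. Then
\[
J_w\in\cO(b),\qquad\{H_*,J_w\}\in\cO(W).
\]
Both are finite sums $\sum\e^jG_{j,d}[w]$, over a set of pairs $(j,d)$ which does not depend on $w$. Each $G_{j,d}[w]$ is a fixed finite combination of homogeneous parts of iterated brackets of $w\cdot Y$ with fixed elements of the spaces $\cP_{d'}$. By Lemma \ref{alg}(i), there is $\tau_0$, independent of $s$, such that for every $\alpha\ge0$,
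\begin{equation}\label{unif}
|w_n|\lesssim n^\alpha\quad\Longrightarrow\quad G_{j,d}[w]\text{ is bounded in }\cP_d^{\alpha+\tau_0}.
\end{equation}
Put $\tau=\tau_0+4$ and $s_1=\tau$. Our sequences satisfy $|w_n|\lesssim K^\tau n^{2\sigma-\tau}$. So $K^{-\tau}G_{j,d}[w]$ is bounded in $\cP_d^{2\sigma-4}$, uniformly in $K$. By Lemma \ref{alg}(ii), $J_w$ and $\{H_*,J_w\}$ are smooth functions for $z\in\mathfrak h^{\sigma-2}$. Along the solution, a term of weight $W'$ is at most $C_BK^\tau\e^{W'}$, and the differential $dJ_w$ has norm at most $C_BK^\tau$.

\smallskip
{\em Variation of $J_w$.} In the coordinates $\zeta$, the field $X_P$ is $d\Phi(u)[\partial_x\nabla F(u)]$. It is smooth from $\mathfrak h^\sigma$ to $\mathfrak h^{\sigma-2}$. In the coordinates $(\theta,y,z)$, the components of $X_{P_*}$ are Taylor polynomials of those of $X_P$, of degree at least $d_*-1$. Hence along the solution, $X_P-X_{P_*}$ has norm at most $C_B\delta^{d_*}\le C_B\e^W$, the $z$ component being measured in $\mathfrak h^{\sigma-2}$. The formal bracket $\{H_*,J_w\}$ equals $dJ_w[X_{H_*}]$ for finitely supported $z$, and by continuity for all $z\in\mathfrak h^\sigma$. Since $z(t)$ is $C^1$ in $\mathfrak h^{\sigma-2}$, we get
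\begin{equation}\label{var}
\Big|\frac d{dt}J_w\Big|=\big|\{H_*,J_w\}+\e\,dJ_w[X_P-X_{P_*}]\big|\le C_BK^\tau\e^W .
\end{equation}
Choose $0<\eta_0\le W-r-2b$ such that none of the finitely many weights occurring in $J_w$ lies in $(2b,2b+\eta_0)$. Set $\beta=\eta_0/(2\tau)$. For small $\e$, \eqref{var} gives $|J_w(t)-J_w(0)|\le\delta^2$ on $[0,T]$.

\smallskip
{\em The variables $y$.} The function $w^{(m)}\cdot Y$ commutes with the resonant elements $\chi_i$. So $J_{w^{(m)}}-w^{(m)}\cdot Y$ contains only positive powers of $\e$. By \eqref{unif} with $\alpha=0$, it is $O(\e)$. Hence $|w^{(m)}\cdot Y(t)|\le C\delta$ for all $m\in S$. The indices in $S^\bot$ contribute $O(B^2\delta^2)$ to this sum, and the matrix $(\min(m,m'))_{m,m'\in S}$ is invertible. Thus $|y(t)|\le C\delta$.

\smallskip
{\em The variables $z$.} Since $w^*$ vanishes on $S$, the function $w^*\cdot Y$ has weight $2b$. It is comparable to $\|(z_n)_{n\le K}\|_\sigma^2$, uniformly in $K$. Moreover
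\[
\mathcal U^{-1}(w^*\cdot Y)\in e^{-\ad_\chi}(w^*\cdot Y)+\cO(3b).
\]
So all terms of $J_{w^*}-w^*\cdot Y$ have weight at least $2b$. Those of larger weight contribute at most $C_BK^\tau\e^{\eta_0}\delta^2\le\delta^2$. Those of weight exactly $2b$ contain a positive power of $\e$, and therefore have degree at most one. By \eqref{unif} with $\alpha=2\sigma$ and Lemma \ref{alg}(iii), they are at most $CB\delta^2$, with $C$ independent of $K$ and $B$. We conclude that $w^*\cdot Y(t)\le CB\delta^2$.
\end{proof}

\section{The high frequencies}\label{sec4}

This section does not use integrability. By a solution bounded in $H^s$ we mean one which is also continuous in time with values in $L^2$.

\begin{theorem}\label{high}
Let $f$ be smooth. For every integer $M\ge1$ there is $s_2(M)$ such that for all $s\ge s_2(M)$ and $R>0$ there are $C,\e_0>0$ with the following property. Let $0<\e\le\e_0$, and let $u$ solve \eqref{eq} on an interval $[0,T]$ of any length, with $\|u(t)\|_s\le R$. Then for all $\lambda\ge1$ and $t\in[0,T]$,
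\begin{equation}\label{tail}
\|\Pi_{[\lambda,2\lambda)}u(t)\|\le C\|\Pi_{[\lambda/C,C\lambda]}u(0)\|+C(1+t)\lambda^{-s-M}.
\end{equation}
\end{theorem}

We may assume that $\lambda$ is large. All bounds below are uniform in $\lambda$, $\e$, $T$ and $u$. Put $\underline u=\Pi_{[-\sqrt\lambda,\sqrt\lambda]}u$ and consider the symmetric operator
\begin{equation}\label{A}
A=d\nabla H(\underline u)=\Lambda a_2\Lambda+a_1\Lambda+\Lambda a_1+a_0 .
\end{equation}
In this section $a_2=1+\e f_{pp}$, $a_1=\e f_{up}$ and $a_0=-2\underline u+\e f_{uu}$, evaluated at $(\underline u,\Lambda\underline u)$. We choose $\e_0$ so that $|a_2-1|\le1/10$.

Let $\cS_L$ be the class of families of functions $g(t,x)$ with
\[
|\partial_t^i\partial_x^jg|\le C_j\lambda^{(i+j-L)_+/2}\qquad\text{for }0\le i\le L\text{ and all }j\ge0 .
\]
It is stable under products, composition with smooth functions, means in $x$, and primitives of functions with zero mean. Differentiation maps $\cS_L$ to $\cS_{L-1}$. By the equation, $\partial_t^iu$ is bounded in $H^{s-2i}$ for $2i\le s$, see \eqref{uj}. Hence $a_0,a_1,a_2\in\cS_L$ if $s\ge2L+2$. The number $L$ will be large in terms of $M$ only.

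We call a family {\em negligible} if it is $O(\lambda^{-j})$ in $H^j$ for every $j$. Define a diffeomorphism $\varphi_0(t,\cdot)$ of $\T$ by requiring that $\varphi_0-x$ has zero mean and
\[
\varphi_0'=a_2^{-1/2}\Big/\int a_2^{-1/2}\ \in[\tfrac34,\tfrac54].
\]
A prime denotes $\partial_x$. For $g\in\cS_0$ and integers $n,j$, repeated integration by parts gives, for every $l$,
\begin{equation}\label{nsp}
|\langle ge^{\ii n\varphi_0}|e^{\ii jx}\rangle|\lesssim_l(\lambda+|n|+|j|)^{-l}\qquad\text{if }\inf_x|n\varphi_0'-j|\gtrsim\lambda+|n|+|j| .
\end{equation}
In particular, for $\lambda/8\le n\le8\lambda$, the function $ge^{\ii n\varphi_0}$ has its frequencies in $[n/2,2n]$, up to a negligible term. Fix $\psi\in C_c^\infty(\frac18,8)$ with $0\le\psi\le1$ and $\psi=1$ on $[\frac14,4]$.

\begin{lemma}\label{wkb}
Let $J=2M+5$, and let $s$ be large in terms of $M$. There are periodic functions $\varphi_1,\dots,\varphi_J\in\cS_1$, with $\varphi_1$ real, such that for all integers $\lambda/8\le n\le8\lambda$ the function
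\[
\phi_n=\exp\Big(\ii n\sum_{j=0}^Jn^{-j/2}\varphi_j\Big)
\]
satisfies, with some $\Omega_n(t)\in\C$ and $g_n\in\cS_0$,
\begin{equation}\label{wkbeq}
\partial_t\phi_n-A\partial_x\phi_n=\ii\Omega_n\phi_n+\lambda^{-M-1}g_n\phi_n+\text{negligible}.
\end{equation}
\end{lemma}

\begin{proof}
Put $h=n^{-1/2}$ and $\varphi=\sum h^j\varphi_j$. If $\varphi_1$ is real, then $\phi_ne^{-\ii n\varphi_0}\in\cS_0$. Write $\psi(\xi)\sqrt\xi=\int_\R\mathsf k(y)e^{-\ii y\xi}dy$ with a Schwartz function $\mathsf k$. By \eqref{nsp}, for $g\in\cS_0$,
\[
\Lambda(g\phi_n)=h^{-1}\phi_n\,\mathsf Tg+\text{negligible},\qquad
\mathsf Tg(x)=\int_\R\mathsf k(y)\,g(x-h^2y)\,e^{\ii h^{-2}(\varphi(x-h^2y)-\varphi(x))}\,dy .
\]
The exponential is bounded, because $\varphi_0$ and $\varphi_1$ are real. Its exponent equals $-\ii y\int_0^1\varphi'(x-\vartheta h^2y)\,d\vartheta$. So $\mathsf Tg$ is smooth in $h\in[0,1]$, where we now treat $h$ as a free variable. Its $i$th derivative in $h$ belongs to $\cS_0$ whenever $g$ and the $\varphi_j'$ belong to $\cS_i$. Its Taylor coefficients at $h=0$ are polynomials in $(\varphi_0')^{\pm1/2}$ and in derivatives of $g$ and of the $\varphi_j'$. The first one is $(\varphi_0')^{1/2}g$. For $j\geq1$, the function $\varphi_j$ first appears in the coefficient of $h^j$, through the term $\frac12(\varphi_0')^{-1/2}\varphi_j'g$.

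Up to a negligible term, $A\partial_x\phi_n-\partial_t\phi_n$ equals $\ii h^{-4}\phi_n\,\mathcal E$, where
\[
\mathcal E=\big(\mathsf Ta_2\mathsf T+h(a_1\mathsf T+\mathsf Ta_1)+h^2a_0\big)\varphi'-h^2\partial_t\varphi .
\]
The Taylor coefficients of $\mathcal E$ in $h$ are
\[
\mathcal E_0=a_2(\varphi_0')^2,\qquad\mathcal E_j=2a_2\varphi_0'\varphi_j'+\mathcal R_j\quad(1\le j\le J).
\]
Here $\mathcal R_j$ depends only on $a_0,a_1,a_2$, on $\varphi_0,\dots,\varphi_{j-1}$, and on finitely many of their derivatives. In particular $\mathcal R_1=2a_1(\varphi_0')^{3/2}$ is real.

The coefficient $\mathcal E_0$ is independent of $x$. Define $\varphi_j$ successively as the zero mean primitive of $(\Theta_j(t)-\mathcal R_j)/(2a_2\varphi_0')$, where the number $\Theta_j(t)$ is chosen so that this function has zero mean. Then $\varphi_1$ is real, and $\mathcal E_j=\Theta_j$ is independent of $x$ for $j\le J$. The number of derivatives used depends only on $J$. So for large $L$, the Taylor remainder of $\mathcal E$ lies in $h^{J+1}\cS_0$. Since $h^{J-3}=n^{-M-1}$, \eqref{wkbeq} follows.
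\end{proof}

Next we show that the $\phi_n$ detect the $L^2$ norm at frequency $\lambda$. Put
\[
\mathcal Q_t(v)=\Big(\sum_n\psi(n/\lambda)\,|\langle v|\phi_n(t)\rangle|^2\Big)^{1/2},\qquad\widetilde\Pi=\Pi_{[\lambda/16,16\lambda]} .
\]

\begin{lemma}\label{frame}
For $v\in L^2$ and every $l$,
\[
\mathcal Q_t(v)\lesssim\|\widetilde\Pi v\|+\lambda^{-l}\|v\|,\qquad
\|\Pi_{[\lambda,2\lambda)}v\|\lesssim\mathcal Q_t(v)+\lambda^{-1/4}\|\widetilde\Pi v\|+\lambda^{-l}\|v\| .
\]
\end{lemma}

\begin{proof}
By \eqref{nsp}, we may assume that $v=\widetilde\Pi v$. Let $\alpha=e^{\ii\varphi_2}$ and $\phi^0_n=\alpha e^{\ii n\varphi_0}$ for all $n\in\Z$. Define $\mathcal Q^0_t$ like $\mathcal Q_t$, with $\phi_n^0$ in place of $\phi_n$. The numbers $\langle v|\phi_n^0\rangle$ are the Fourier coefficients of $(v\bar\alpha/\varphi_0')\circ\varphi_0^{-1}$. Hence $\mathcal Q_t^0(v)\lesssim\|v\|$ and
\[
v=\frac{\varphi_0'}{\bar\alpha}\sum_{n\in\Z}\langle v|\phi_n^0\rangle e^{\ii n\varphi_0}.
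\]
By \eqref{nsp}, the terms with $n\notin[\lambda/4,4\lambda]$ contribute $O(\lambda^{-l}\|v\|)$ to $\Pi_{[\lambda,2\lambda)}v$. The sum of the others has norm $\lesssim\mathcal Q_t^0(v)$.

It remains to show that $|\mathcal Q_t(v)^2-\mathcal Q_t^0(v)^2|\lesssim\lambda^{-1/2}\|v\|^2$. This difference is a Hermitian form with kernel
\[
\sum_n\psi(n/\lambda)\,e^{\ii n(\varphi_0(x)-\varphi_0(y))}\,\varsigma(n,x,y),\qquad
\varsigma=e^{\ii\sqrt n(\varphi_1(x)-\varphi_1(y))}\alpha_n(x)\overline{\alpha_n(y)}-\alpha(x)\overline{\alpha(y)},
\]
where $\alpha_n=\exp(\ii\sum_{j\ge2}n^{1-j/2}\varphi_j)$. Let $d$ be the distance between $x$ and $y$ in $\T$. For $0\le i\le3$,
\[
|\partial_n^i\varsigma|\lesssim\lambda^{-i}\big(\lambda^{-1/2}+\sqrt\lambda\,d+(\sqrt\lambda\,d)^3\big).
\]
Sum by parts three times if $\lambda d>1$. The kernel is then bounded by a multiple of
\[
\lambda\langle\lambda d\rangle^{-3}\big(\lambda^{-1/2}+\sqrt\lambda\,d+(\sqrt\lambda\,d)^3\big)\lesssim\lambda^{-1/2}\big(1+\lambda\langle\lambda d\rangle^{-2}\big).
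\]
Schur's test gives the claim.
\end{proof}

\begin{proof}[Proof of Theorem \ref{high}]
Write
\[
\nabla H(u)=Au+\big(\nabla H(\underline u)-A\underline u\big)+\mathcal N .
\]
The middle term is $O(\lambda^{(j+1)/2})$ in $H^j$ for every $j$, so its part at frequencies $\ge\lambda/16$ is negligible. The Taylor remainder has the form $\mathcal N=\mathcal N_0+\Lambda\mathcal N_1$. Here the $\mathcal N_i$ are quadratic forms in $(u-\underline u,\Lambda(u-\underline u))$, with coefficients bounded in $H^{s-1/2}$. The tame product estimate gives
\[
\|\mathcal N\|_{s-1}\lesssim\|u-\underline u\|_2\lesssim\lambda^{1-s/2}.
\]
Thus $|\langle\partial_x\mathcal N|\phi_n\rangle|\lesssim\lambda^{-s+3-s/2}\le\lambda^{-s-M-1}$ if $s\ge2M+8$.

Let $\mathsf c_n=\langle u|\phi_n\rangle$. By \eqref{nsp}, both $\mathsf c_n$ and $\langle u|g_n\phi_n\rangle$ are $O(\lambda^{-s})$. The equation and \eqref{wkbeq} now give
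\begin{equation}\label{cn}
\dot{\mathsf c}_n=-\ii\overline{\Omega_n}\,\mathsf c_n+O(\lambda^{-s-M-1}).
\end{equation}

The Hamiltonian structure controls the imaginary part of $\Omega_n$. Put
\[
\mathsf N_n=n^{-1}\langle D\phi_n|\phi_n\rangle=\int\Re\varphi'\,|\phi_n|^2 .
\]
For large $\lambda$ this lies between two positive constants. Since $A$ is symmetric, $\Re\langle A\partial_x\phi_n|D\phi_n\rangle=0$. So \eqref{wkbeq} yields
\[
\dot{\mathsf N}_n=-2\Im\Omega_n\,\mathsf N_n+O(\lambda^{-M-1}).
\]
Together with \eqref{cn}, this shows that $\tilde{\mathsf c}_n=\mathsf c_n/\sqrt{\mathsf N_n}$ satisfies
\[
\frac d{dt}\tilde{\mathsf c}_n=-\ii\Re\Omega_n\,\tilde{\mathsf c}_n+O(\lambda^{-s-M-1}).
\]
Hence $|\mathsf c_n(t)|\lesssim|\mathsf c_n(0)|+t\lambda^{-s-M-1}$. Sum the squares over the $O(\lambda)$ values of $n$ and apply Lemma \ref{frame}. We obtain
\[
\|\Pi_{[\lambda,2\lambda)}u(t)\|\lesssim\|\widetilde\Pi u(0)\|+\lambda^{-1/4}\|\widetilde\Pi u(t)\|+(1+t)\lambda^{-s-M}.
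\]
The interval $[\lambda/16,16\lambda]$ is covered by nine intervals $[\lambda',2\lambda')$, so we can insert this inequality into itself. After $4M$ steps, the term containing $u(t)$ is $O(\lambda^{-M-s})$. This proves \eqref{tail}.
\end{proof}

\section{Proofs of Theorem \ref{main} and Theorem \ref{smooth}}\label{sec5}

Both theorems follow from the next proposition.

\begin{proposition}\label{crit}
Let $f$ be smooth, $I$ Diophantine, $r>0$ and $b\in(\frac12,1]$. If {\bf (NR)} holds, or if $r<1+3b$, then {\bf (St)} holds.
\end{proposition}

\begin{proof}
The symmetry $(t,x)\mapsto(-t,-x)$ preserves \eqref{eq} and $\cT_I$, so we consider $t\ge0$. Take $\beta$ and $s_1$ from Proposition \ref{low}. Then choose an integer $M\ge\max(3,2(r+1)/\beta)$, and put $s_*=\max(s_1,s_2(M)+2,7)$. Let $s\ge s_*$, $R=1+\max_{q\in\cT_I}\|q\|_s$, $\delta=\e^b$ and $K=\e^{-\beta}$.

\smallskip
{\em Continuation.} Choose $s'\in(s-2,s]$ of the form $2l+\frac12$ with $l\in\N$. Let $\|u_0\|_s\le R$. By Proposition \ref{lwp}, there is a solution on a time interval of fixed length, with a fixed bound in $H^{s'}$. Apply Theorem \ref{high} at the level $s'$. Since $s'+M>s$, the sum of $\lambda^{2s}\sup_t\|\Pi_{[\lambda,2\lambda)}u(t)\|^2$ over dyadic $\lambda$ is finite. As $u$ is real, it is continuous in $H^s_0$. So the solution is unique and can be continued in $C_tH^s_0$ as long as $\|u(t)\|_s\le R$.

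\smallskip
{\em Bootstrap.} Let $B\ge2$. Suppose that $\dist_s(u(t),\cT_I)\le B\delta$ on $[0,T]$, with $T\le\e^{-r}$. Below, the constants $C$ do not depend on $B$, provided $\e$ is small in terms of $B$. Let $q$ and $\tilde u$ be the functions with coordinates $(\theta,0,0)$ and $(\theta,y,(z_n)_{n\le K})$, where $(\theta,y,z)$ are the coordinates of $u(t)$. Then $q\in\cT_I$. The map $\Psi$ is Lipschitz near the torus, both at the level $s$ and at the level $0$. So Proposition \ref{low} gives
\[
\|\tilde u-q\|_s\le C\sqrt B\,\delta,\qquad\|u-\tilde u\|_0\le C\|(z_n)_{n>K}\|_{1/2}\le CK^{-s}B\delta .
\]
With $\Pi=\Pi_{(-\sqrt K,\sqrt K)}$ it follows that
\[
\|\Pi(u-q)\|_s\le C\sqrt B\,\delta+CK^{-s/2}B\delta\le C\sqrt B\,\delta .
\]

The torus is bounded in $H^{s+M}$, and $K^{-M/2}\le\e^{r+1}$. Hence the parts of $q$ and of $u_0$ at frequencies $\gtrsim\sqrt K$ are $O(\delta)$ in $H^s$. Apply \eqref{tail} at the level $s$ with $\lambda=2^j\sqrt K$, $j\ge0$, multiply by $\lambda^s$, and sum the squares. This gives
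\[
\|(1-\Pi)(u-q)\|_s\le C\delta+C\e^{-r}K^{-M/2}\le C\delta .
\]
Altogether $\dist_s(u(t),\cT_I)\le C\sqrt B\,\delta$ on $[0,T]$. Fix $B$ so large that $C\sqrt B\le B/2$, and then take $\e$ small. By continuity, the solution exists up to the time $\e^{-r}$ and stays within $B\delta$ of $\cT_I$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
If $f\notin\mathcal F_{\rm int}$, combine Theorem \ref{dich} with Proposition \ref{crit}. If $f\in\mathcal F_{\rm int}$, then \eqref{eq} reads
\[
\partial_tu=\partial_x(\alpha_1|\partial_x|u-\alpha_2u^2+\alpha_3u)
\]
with constants $\alpha_1,\alpha_2=1+O(\e)$ and $\alpha_3$. The function $v=(\alpha_2/\alpha_1)u$ solves the BO equation, up to a rescaling of time and a translation in $x$. So it is global, and all the $|\zeta_n(v)|$ are constant. Therefore $\dist_s(v(t),\cT_I)\le C\e^b$ for all $t$, and the same holds for $u$. Uniqueness follows from Proposition \ref{lwp}.
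\end{proof}

\begin{proof}[Proof of Theorem \ref{smooth}]
Item (i) is contained in Proposition \ref{crit}. For (ii), let $\nu$ and $\tilde\nu$ be the corrections associated with $f$ and with $u^4$. By Theorem \ref{dich}, $\tilde\nu(I)$ satisfies {\bf (NR)} for almost every $I$. Fix such an $I$, fix $d$, and take the corresponding $L$. For $|k|\le d$ and $n(k)>L$, the set of $\mu$ with
\[
|k\cdot(\nu+\mu\tilde\nu)(I)|<n(k)^{-L-d-2}
\]
has measure at most $2n(k)^{-d-2}$. These numbers are summable over $k$. So $\nu+\mu\tilde\nu$ satisfies {\bf (NR)} at $I$ for almost every $\mu$. The set of pairs $(\mu,I)$ with this property is a Borel set. We conclude by Fubini's theorem and Proposition \ref{crit}.
\end{proof}

\appendix

\section{The Birkhoff map at finite gap potentials}\label{appA}

We recall the inverse spectral formulas of \cite[Sections 3, 4 and 7]{GK}. The eigenvalues of the Lax operator are $\lambda_l=l-\sum_{j>l}\gamma_j$, $l\ge0$. Put $\zeta_0=1$ and define the positive numbers
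\[
\kappa_0=\prod_{j\ge1}\Big(1-\frac{\gamma_j}{\lambda_j-\lambda_0}\Big),\qquad
\kappa_l=\frac1{\lambda_l-\lambda_0}\prod_{1\le j\ne l}\Big(1-\frac{\gamma_j}{\lambda_j-\lambda_l}\Big)\quad(l\ge1).
\]
The matrix $(\mathsf M_{jl})_{j,l\ge0}$ of the adjoint shift in the basis of normalized eigenfunctions is determined by
\begin{equation}\label{M}
\mathsf M_{jl}=\mathsf M_{j,j+1}\sqrt{\frac{\kappa_l}{\kappa_{j+1}}}\ \frac{\zeta_{j+1}\bar\zeta_l}{\lambda_l-\lambda_j-1}\quad(l\ne j+1),\qquad\mathsf M_{j,j+1}>0,\qquad\sum_l|\mathsf M_{jl}|^2=1 .
\end{equation}
If $\zeta_j=0$ for all $j>n$, then
\begin{equation}\label{Q}
\Psi(\zeta)=-2\Re\frac{DQ}Q,\qquad Q(x)=\det\big({\rm Id}-e^{\ii x}(\mathsf M_{jl})_{0\le j,l<n}\big),
\end{equation}
and $Q$ has no zero on $\T$.

As in Section \ref{sec2}, let $V_n$ and $U_n$ be the values of $\partial_{\zeta_n}\Psi$ and $\partial_{\zeta_n}\partial_{\bar\zeta_n}\Psi$ at $\zeta\in\C^S$. A formula for $V_n$ and its expansion are in \cite[Lemma 2.1 and Theorem 2.1]{KM}. We also need $U_n$, and we derive both from \eqref{Q}.

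\begin{lemma}\label{deriv}
Let $n\ge N+2$.

\noindent (i) The functions $U_n$ and $n^{-1/2}e^{-\ii nx}V_n$ are real analytic in $(x,\zeta,1/n)$ near $\T\times\C^S\times\{0\}$.

\noindent (ii) If $\zeta_m=-\sqrt m\,\varrho(1-\varrho^2)^{-1/2}$ and all other coordinates vanish, then \eqref{V} holds, and $U_n$ is a real multiple of $\partial_\varrho q$.
\end{lemma}

\begin{proof}
(i) Let the coordinates be supported in $S\cup\{n\}$. For $N\le j\le n-2$, the row $j$ and the column $j+1$ of $\mathsf M$ have the single nonzero entry $\mathsf M_{j,j+1}=1$. Eliminating them gives
\[
Q=\det\big({\rm Id}-{\rm diag}(e^{\ii x},\dots,e^{\ii x},e^{\ii(n-N)x})\,\widetilde{\mathsf M}\big),
\]
where $\widetilde{\mathsf M}$ consists of the columns $0,\dots,N$ of the rows $0,\dots,N-1$ and $n-1$.

The numbers $\kappa_l$, $l\le N$, and $n\kappa_n$ are positive and real analytic in $(\zeta,\gamma_n,1/n)$ near $\C^S\times\{0\}\times\{0\}$. By \eqref{M}, the first $N$ rows of $\widetilde{\mathsf M}$ are analytic in the same variables. The last row is $n^{-1/2}\zeta_n$ times an analytic vector. Expanding along the last row,
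\[
Q=Q_0+n^{-1/2}\zeta_ne^{\ii(n-N)x}Q_1 ,
\]
with $Q_0,Q_1$ real analytic in $(x,\zeta,\gamma_n,1/n)$. At $\gamma_n=0$, the function $Q_0$ does not depend on $n$ and has no zero. The claim follows from
\[
V_n=-n^{-1/2}D\big(e^{\ii(n-N)x}Q_1/Q_0\big),\qquad U_n=-2\Re D\big(\partial_{\gamma_n}Q_0/Q_0\big),
\]
both evaluated at $\gamma_n=0$.

(ii) We may take $S=\{m\}$. Then $Q_0=1-\mathsf M_{m-1,0}e^{\ii mx}$, and $\mathsf M_{m-1,0}$ is real for every $\gamma_n$. At $\gamma_n=0$ we have $\lambda_0=-mg$, $\lambda_m=m$, and
\[
\kappa_0=1-\varrho^2,\quad\sqrt{\kappa_m}\,\zeta_m=-\varrho,\quad\kappa_n=\frac{t-1}{mt(\xi-1)},\quad\mathsf M_{m-1,0}=\varrho,\quad\mathsf M_{m-1,m}=\sqrt{1-\varrho^2}.
\]
This proves the claims on $q$ and $U_n$. To first order in $\zeta_n$,
\[
\mathsf M_{n-1,0}=-\frac{\zeta_n}{\sqrt{\kappa_n}}\frac{\sqrt{1-\varrho^2}}{mt},\qquad\mathsf M_{n-1,m}=\frac{\zeta_n}{\sqrt{\kappa_n}}\frac{\varrho}{n-m}.
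\]
The determinant reduces to one of size two,
\[
Q=Q_0\big(1-e^{\ii(n-m)x}\mathsf M_{n-1,m}\big)-e^{\ii nx}\mathsf M_{m-1,m}\mathsf M_{n-1,0}.
\]
Hence, with $E_t$ as in \eqref{E},
\[
V_n=-\frac1{\sqrt{\kappa_n}}D\Big(\frac{1-\varrho^2}{mt}\,\frac{e^{\ii nx}}{1-\varrho e^{\ii mx}}-\frac{\varrho\,e^{\ii(n-m)x}}{n-m}\Big)=-\frac{e^{\ii nx}E_t(mx)}{t\sqrt{\kappa_n}} ,
\]
which is \eqref{V}.
\end{proof}

\section{Local existence and uniqueness}\label{appB}

\begin{proposition}\label{lwp}
Let $f$ be smooth, and let $s=2l+\frac12$ with an integer $l\ge2$. For every $R>0$ there are $\e_0,T,R'>0$ such that for $0<\e\le\e_0$ and $u_0\in H^s_0$ with $\|u_0\|_s\le R$, equation \eqref{eq} has a solution on $[-T,T]$ with $u(0)=u_0$ and $\|u(t)\|_s\le R'$. It is unique among solutions bounded in $H^s$.
\end{proposition}

\begin{proof}
{\em Existence.} Let $\Pi=\Pi_{[-n,n]}$ and consider the Galerkin system $\dot u=X(u):=\partial_x\Pi\nabla H(u)$, $u(0)=\Pi u_0$. All bounds below are uniform in $n$. For $\tau\ge0$, the map $X:H^{\tau+2}\to H^\tau$ and all its derivatives are bounded on bounded sets. The time derivatives $u^{(j)}=\partial_t^ju$ satisfy, for $j\ge1$,
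\begin{equation}\label{uj}
u^{(j+1)}=dX(u)[u^{(j)}]+\sum_{i\ge2}\ \sum_{j_1+\dots+j_i=j}C_{j_1\dots j_i}\,d^iX(u)[u^{(j_1)},\dots,u^{(j_i)}],
\end{equation}
where $j_1,\dots,j_i\geq1$. By induction, $\|u^{(j)}\|_\tau\le C(\|u\|_{\tau+2j})$ for $\tau\ge0$. This also holds without the projection.

Let $A=d\nabla H(u)$. It has the form \eqref{A}, so $A$ and $\partial_tA$ map $H^{1/2}$ to $H^{-1/2}$ with norms at most $C(\|u\|_s)$. Put $v=u^{(l)}$. By \eqref{uj}, $\dot v=\partial_x\Pi Av+\mathcal N$. The term $\mathcal N$ involves only the $u^{(j)}$ with $j<l$, which are controlled in $H^{5/2}$. So $\|\mathcal N\|_{1/2}\le C(\|u\|_s)$. Since $\partial_x\Pi$ is skew adjoint, $\mathsf E=\langle Av|v\rangle$ satisfies
\[
|\dot{\mathsf E}|=|\langle(\partial_tA)v|v\rangle+2\langle Av|\mathcal N\rangle|\le C(\|u\|_s).
\]

Assume that $\|u\|_s\le R'$ on a time interval around $0$. If the interval is short in terms of $R'$, then interpolation with the bound on $\dot u$ gives $\|u\|_{s-1/2}\le R+1$. For $\e=0$, each nonlinear term of $v$ contains at most $2l-1$ derivatives. Hence
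\[
\|v-(\partial_x|\partial_x|)^lu\|_{1/2}\le C(R)+\e C(R'),\qquad\|v\|_0\le C(R).
\]
Also $|\mathsf E-\|v\|_{1/2}^2+2\int uv^2|\le\e C(R')$. So if $\e$ is small in terms of $R'$,
\[
\tfrac12\|u\|_s^2-C(R)\le\mathsf E\le2\|u\|_s^2+C(R).
\]
Choose $R'$ large in terms of $R$, and then $\e_0$ and $T$ small. The bound $R'$ improves to $R'/2$, and so it holds on $[-T,T]$. By compactness, a subsequence of the Galerkin solutions converges in $C([-T,T],H^{s-1}_0)$ to a solution.

\smallskip
{\em Uniqueness.} Let $u$ be this solution, let $u+v$ be another one, and suppose that $v(t_0)=0$. Then $\dot v=\partial_x\bar Av$ with $\bar A=\int_0^1d\nabla H(u+\vartheta v)\,d\vartheta$. This operator has the form \eqref{A}, with coefficients of class $C^1$ in $(t,x)$, and $a_2\ge\frac12$ for $t$ near $t_0$. For large $C$, the quantity $\langle\bar Av|v\rangle+C\|v\|^2$ is comparable to $\|v\|_{1/2}^2$. Its time derivative is
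\[
\langle(\partial_t\bar A)v|v\rangle+C\langle[\partial_x,\bar A]v|v\rangle=O(\|v\|_{1/2}^2).
\]
By Gronwall's lemma, $v=0$ near $t_0$. So the set of times where $v$ vanishes is open and closed.
\end{proof}

\end{document}
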